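\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\newtheorem{claim}[theorem]{\indent\sc Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[A weakly fourth order differential structure]{A weakly fourth order differential structure and the curvature tensor under a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
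We prove that the harmonic charts of an $\RCD(K,N)$ space, in particular of a Ricci limit space, form a $C^4$-atlas in the sense of Lusin, in which the metric and the measure are $C^2$. These orders are optimal. We obtain a Riemann curvature tensor at almost every point, which satisfies the Ricci bound and describes the distance. On noncollapsed manifolds and their limits we prove an a priori $L^p$-bound for the full curvature tensor for every $p<1$. It fails for $p=1$ in every dimension $n\ge4$.
\end{abstract}

\maketitle

\section{Introduction}
Let $Z$ be a Borel subset of $\R^k$. We call a function on $Z$ \textit{weakly $C^j$} if almost all of $Z$ is covered by countably many Borel sets on each of which it is the restriction of a $C^j$-function on $\R^k$. \textit{Weakly $C^{j,\alpha}$} is defined in the same way.

Let $(X,d,\m)$ be an $\RCD(K,N)$ space with $N<\infty$ and essential dimension $k\ge1$. Every measured Gromov-Hausdorff limit of complete $n$-manifolds with $\Ric\ge-(n-1)$, collapsed or not, is an example. Almost all of $X$ is covered by \textit{harmonic charts} $(A,u)$, where $u=(u^1,\dots,u^k)$ is harmonic on an open set and bi-Lipschitz on its Borel subset $A$ (see Section 2.2). We identify $A$ with $u(A)$ and define the metric and the density of the measure by
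\[
g^{ab}=\langle\nabla u^a,\nabla u^b\rangle,\qquad u_\#(\m|_A)=\theta\,dz .
\]

Honda \cite{Ho} proved that a Ricci limit space has a weakly second order differential structure: the $g^{ab}$ and the Jacobi matrices of the transition maps are weakly Lipschitz. This gives a Levi-Civita connection, but it is one derivative short of curvature. We are thus led to ask:

\textbf{Question}: \textit{how many weak derivatives do the metric and the harmonic atlas have? Is there a curvature tensor at almost every point?}

Gigli \cite{Gi2} developed second order calculus on all $\RCD$ spaces, with a measure-valued Ricci tensor (see also Han \cite{Han}), and defined a distributional Riemann tensor in \cite{Gi3}. Lebedeva-Petrunin \cite{LP} constructed a measure-valued curvature tensor on smoothable Alexandrov spaces. To our knowledge, no second derivatives of $g^{ab}$ have been obtained almost everywhere from a lower Ricci bound alone. Our first main result answers the question.

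\begin{theorem}\label{main}
In every harmonic chart of $X$ the following hold.
\begin{enumerate}
\item $g^{ab}$ and $\theta$ are weakly $C^2$, and $\partial_a(\theta g^{ab})=0$ a.e.
\item Every harmonic function on an open set is weakly $C^4$. In particular, all transition maps between harmonic charts are weakly $C^4$.
\item Every $f\in W^{1,2}_{\loc}$ whose Laplacian is a Radon measure is weakly $C^2$, and the absolutely continuous part of $\Delta f$ has density $g^{ab}\partial_{ab}f$.
\end{enumerate}
None of these orders can be raised by any $\alpha>0$, even for noncollapsed limits of manifolds with uniformly bounded sectional curvature.
\end{theorem}

Part (3) applies to distance functions. Hence the H\"older exponent $\alpha(n)<1$ obtained in \cite{Ho} for angles and distance coordinates can be replaced by $1$:

\begin{corollary}\label{angle}
For all $p,q\in X$, the function $d_p=d(p,\cdot)$ is weakly $C^2$ and $x\mapsto\cos\angle pxq$ is weakly $C^1$. Rectifiable coordinate systems made of distance functions have weakly $C^2$ transition maps.
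\end{corollary}

By Theorem \ref{main}, the classical coordinate formulas define a Riemann tensor $\Rm$ and a Ricci tensor $\Ric$ a.e.\ on $X$, independently of the chart. We use the sign for which $\Rm(v,w,w,v)\ge0$ on the sphere. We also get a weakly $C^2$ function $V$, defined by $\theta=e^{-V}\sqrt{\det g_{ab}}$. The second main result relates these objects to the geometry of $X$.

\begin{theorem}\label{curv}
The following hold at a.e.\ $x\in X$.
\begin{enumerate}
\item If $N>k$, then $\Ric+\Hess V-\frac{1}{N-k}dV\otimes dV\ge Kg$. If $N=k$, then $dV=0$ and $\Ric\ge Kg$.
\item There is a Lipschitz map $v$ from a neighborhood of $x$ to $(\R^k,g(x))$, with $v(x)=0$, such that for every $\epsilon>0$ the $\m\otimes\m$-proportion of pairs $(y,z)\in B_r(x)^2$ satisfying
\[
\Big|d(y,z)^2-|v(y)-v(z)|^2+\tfrac13\Rm_x\big(v(y),v(z),v(z),v(y)\big)\Big|\le\epsilon r^4
\]
tends to $1$ as $r\to0$.
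\end{enumerate}
\end{theorem}

Our argument is quantitative, and gives the following estimate, which is of interest already for smooth manifolds.

\begin{theorem}\label{Lp}
Let $(X,x_0)$ be a complete $n$-manifold, $n\ge2$, with $\Ric\ge-(n-1)$ and $\mathrm{vol}\,B_1(x_0)\ge v_0>0$, or a pointed Gromov-Hausdorff limit of such manifolds. Then for every $0<p<1$,
\[
\int_{B_1(x_0)}|\Rm|^p\,d\mathcal H^n\le C(n,v_0,p).
\]
For every $n\ge4$ and every $p\ge1$, such an estimate is false, even for smooth metrics on the torus which are arbitrarily $C^1$-close to a flat one.
\end{theorem}

With $\Ric$ in place of $\Rm$, the estimate for manifolds is due to Jiang-Naber; see \cite{Na}, and \cite{JL}, where a later proof is credited to Cucinotta-Mondino. For $n\le3$ the two estimates are equivalent. The $L^1$-bound for $\Ric$ is the noncollapsed form of Yau's conjecture \cite[Conjecture 2.18]{Na}, proved in the K\"ahler case by Jiang-Liu \cite{JL}. Theorem \ref{Lp} shows that its analogue for $\Rm$ is false when $n\ge4$. We do not settle that conjecture, nor whether $\Rm$ obeys a weak $L^1$-bound on the whole ball.

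We now describe the tools. By Bochner's inequality, $\Delta g^{ab}$ is a measure. We show that a function with measure-valued Laplacian coincides, off a small set, with one whose Laplacian is bounded, and to the latter the $L^2$ Hessian estimate applies. This is a form of the obstacle decomposition used for Riesz transforms by Ouyang-Spector-Stockdale \cite{OSS} and Chen-Jiang-Li-Li \cite{CJLL}; our proof of it uses the $L^1$-estimate of Brezis-Strauss \cite{BSt}. For $L^p$ Hessian estimates, $1<p<2$, under a lower Ricci bound, see Cao-Cheng-Thalmaier \cite{CCT}. The passage from mean Taylor expansions to Lusin's property follows Calder\'on-Zygmund \cite{CZ}. The treatment of $\theta$ is in the spirit of Allard's constancy lemma \cite{All}, and that of harmonic functions adapts Caffarelli's iteration \cite{Ca}.

Section 2 recalls the known results we need. Section 3 gives criteria for weak differentiability and proves Theorem \ref{main} (3). Section 4 contains the remaining proofs and the examples.

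\section{Preliminaries}
We write $\Delta=\operatorname{div}\nabla$, sum over repeated indices, and put
\[
[h]_{x,r}=\frac1{\m(B_r(x))}\int_{B_r(x)}|h|\,d\m .
\]
For an open set $U$, let $\mathcal M(U)$ be the space of $f\in W^{1,2}_{\loc}(U)$ whose distributional Laplacian is a signed Radon measure on $U$. Radii are always small. Except in Section 4.4, constants $C$ may depend on the point and the functions under discussion, but not on the radius.

\subsection{Calculus on $\RCD$ spaces}
We use the following standard facts.

(P1) The measure is locally doubling and a local $(1,1)$-Poincar\'e inequality holds \cite{Ra}, with the same ball on both sides since $X$ is geodesic \cite{HK}. Hence, if $h\in W^{1,2}_{\loc}$ and its averages on $B_r(x)$ tend to $h(x)$, then
\begin{equation}\label{tel}
[h-h(x)]_{x,r}\le C\sum_{i\ge0}2^{-i}r\,[\nabla h]_{x,2^{-i}r}.
\end{equation}

(P2) There are cutoff functions $0\le\chi\le1$, equal to $1$ on $B_r(x)$ and supported in $B_{2r}(x)$, with $r|\nabla\chi|+r^2|\Delta\chi|\le C(K,N)$ \cite{MN}.

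(P3) Every $w\in D(\Delta)$ has a Hessian, $|\nabla w|\in W^{1,2}$, and
\[
\int|\Hess w|^2d\m\le\int\big((\Delta w)^2-K|\nabla w|^2\big)d\m,\qquad|\nabla|\nabla w||\le|\Hess w| .
\]
If $w,w'\in D(\Delta)$ are Lipschitz, then $\langle\nabla w,\nabla w'\rangle\in W^{1,2}$, with gradient at most $|\Hess w||\nabla w'|+|\nabla w||\Hess w'|$. See \cite{Gi2,DGP}. These statements localize by cutoff functions.

(P4) If $f$ is locally Lipschitz on $U$ and $\Delta f\in W^{1,2}_{\loc}\cap L^\infty_{\loc}$, then $|\nabla f|^2\in\mathcal M(U)$ and
\begin{equation}\label{boch}
\tfrac12\Delta|\nabla f|^2\ge\Big(\langle\nabla f,\nabla\Delta f\rangle+K|\nabla f|^2+\tfrac1N(\Delta f)^2\Big)\m .
\end{equation}
See \cite{Sa,EKS,Han}.

(P5) If $h$ is harmonic on $B_r(x)$, then $|h|+r|\nabla h|\le C[h]_{x,r}$ on $B_{r/2}(x)$. If $\Delta h\ge-L$ on $B_r(x)$, $L\ge0$, then $h\le C[h]_{x,r}+CLr^2$ a.e.\ on $B_{r/2}(x)$. If $\phi\in W^{1,2}_0(B_r(x))$ and $|\Delta\phi|\le1$, then $|\phi|\le Cr^2$. Functions with bounded Laplacian are locally Lipschitz. See \cite{BM,Ji}.

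\subsection{Harmonic charts}
There is a Borel set $\mathcal R$ of full measure at whose points the tangent cone is $\R^k$, with Lebesgue measure, and $\m(B_r(x))/r^k$ has a finite positive limit. On $\mathcal R$ the measures $\m$ and $\mathcal H^k$ are mutually absolutely continuous, and the tangent module has dimension $k$ \cite{MN,BS,AHT,GP}.

A \textit{harmonic chart} is a pair $(A,u)$ where $u:U\to\R^k$ is harmonic, $A\subset U\cap\mathcal R$ is Borel, $u|_A$ is bi-Lipschitz and $\det(g^{ab})>0$ on $A$. Countably many such charts cover almost all of $X$ \cite{BPS}. By the chain rule,
\begin{equation}\label{chain}
\nabla F(u)=\partial_aF(u)\nabla u^a,\qquad\Delta F(u)=g^{ab}\partial_{ab}F(u)
\end{equation}
for $F\in C^1$ and $F\in C^2$, respectively. By locality, the first formula also computes a.e.\ the gradient of a Sobolev function on any set where it equals $F(u)$.

Uniformly bounded harmonic functions on converging balls subconverge, locally uniformly and in energy, to harmonic functions \cite{AH}. Let $x\in\mathcal R$ be a Lebesgue point of $g^{ab}$ with $\det(g^{ab}(x))>0$. After an affine change of $u$, called \textit{normalizing at $x$}, we have $u(x)=0$ and $g^{ab}(x)=\delta^{ab}$. Every limit of $u/r$ on $(X,d/r,x)$ is Lipschitz and harmonic on $\R^k$, hence linear. Therefore
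\begin{equation}\label{blow}
\text{every such limit is a linear isometry, and }\lim_{y\to x}\frac{|u(y)|}{d(x,y)}=1.
\end{equation}
In particular, for any harmonic $u$, almost all of $\{\det(g^{ab})>0\}$ is a countable union of sets $A$ such that $(A,u)$ is a harmonic chart.

\section{Weak $C^j$-regularity}
\subsection{Functions on a Borel subset of $\R^k$}
The gradient of a $C^1$-function vanishes a.e.\ on its zero set. So a weakly $C^j$ function has a.e.\ well-defined derivatives up to order $j$, and they obey all the rules of classical calculus. The inverse of a bi-Lipschitz weakly $C^j$ map is weakly $C^j$.

We use Whitney's theorem in the following form \cite[Chapter VI]{St}. Let $Z\subset\R^k$ be any set, and let $P_z$, $z\in Z$, be polynomials of degree $<j$ with $|\partial^\alpha P_z(z)|\le L$ and
\begin{equation}\label{wh}
|\partial^\alpha(P_z-P_{z'})(z)|\le L|z-z'|^{j-|\alpha|}\qquad(z,z'\in Z,\ |\alpha|<j).
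\end{equation}
Then some $F\in C^{j-1,1}(\R^k)$ has Taylor polynomial $P_z$ at each $z\in Z$. Moreover, every $C^{j-1,1}$-function is weakly $C^j$ \cite[3.1.15]{Fe}.

\begin{remark}
In \cite{Ho}, $f$ is called weakly twice differentiable if $f$ and $df$ are weakly Lipschitz. This is strictly weaker than being weakly $C^2$. By Alberti's theorem \cite{Al}, some $C^1$-function on $\R^2$ has $df=z_1dz_2$ on a set of positive measure. Thus the identity $d(df)=0$, stated in Section 3.1 of the arXiv version of \cite{Ho}, does not follow from the weaker notion, and we do not use that section. Alberti's theorem also makes any Borel metric Euclidean in suitable Lipschitz charts. So the regularity of $g$ is meaningful only in a distinguished class of charts, such as the harmonic ones.
\end{remark}

\subsection{Taylor expansions in the mean}
From now on $(A,u)$ is a harmonic chart.

\begin{lemma}\label{crit}
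Let $j\ge1$ and let $f$ be locally integrable near $A$. Assume that for a.e.\ $x\in A$ there is a polynomial $P_x$ of degree $<j$ with $[f-P_x(u)]_{x,r}=O(r^j)$. Then $f$ is weakly $C^j$ on $A$. Moreover, if $\tilde f\in C^j(\R^k)$, then for a.e.\ $x\in A$ with $f(x)=\tilde f(u(x))$ we have, for some $r_1>0$,
\begin{equation}\label{dini}
\int_0^{r_1}\frac{[f-\tilde f(u)]_{x,r}}{r^{j+1}}\,dr<\infty,\qquad\text{and hence}\quad[f-\tilde f(u)]_{x,r}=o(r^j).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{blow} and the equivalence of norms in finite dimensions, for a.e.\ $x\in A$, all small $r$ and all polynomials $Q$ of degree $<j$,
\[
\sum_\alpha r^{|\alpha|}|\partial^\alpha Q(u(x))|\le C[Q(u)]_{x,r}.
\]
Split almost all of $A$ into countably many sets of small diameter on which all constants, thresholds for $r$ and coefficients of $P_x$ are uniformly controlled. If $x,y$ lie in one such set and $r=d(x,y)$, then $B_r(x)\subset B_{2r}(y)$, so $[P_x(u)-P_y(u)]_{x,r}\le Cr^j$. This gives \eqref{wh}. Since $f(x)=P_x(u(x))$ at Lebesgue points, $f$ is weakly $C^j$.

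The Whitney extension and $\tilde f$ have the same Taylor polynomial of degree $j-1$ a.e.\ where they agree. So $h=f-\tilde f(u)$ satisfies $[h]_{x,r}=O(r^j)$ at a.e.\ point in question. It suffices to prove \eqref{dini} a.e.\ on a compact set $E$ on which $[h]_{x,r}\le Lr^j$ for all $r\le2r_1$. Note that $h=0$ a.e.\ on $E$. Put $\delta=d(\cdot,E)$. By Fubini's theorem and doubling,
\[
\int_E\int_0^{r_1}\frac{[h]_{x,r}}{r^{j+1}}\,dr\,d\m(x)\le C\int_{\{0<\delta\le r_1\}}|h|\,\delta^{-j}d\m .
\]
For $s\le r_1$ take a maximal $s/4$-separated set $\{y_i\}$ in $\{s/2<\delta\le s\}$. The balls $B_{s/8}(y_i)$ are disjoint and lie in $\{s/4<\delta<2s\}$. Each $B_{s/4}(y_i)$ lies in a ball of radius $2s$ centered on $E$. Therefore
\[
\int_{\{s/2<\delta\le s\}}|h|\,d\m\le CLs^j\,\m(\{s/4<\delta<2s\}).
\]
Summing over $s=2^{-i}r_1$ shows that the double integral is finite. The last assertion of \eqref{dini} follows by doubling.
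\end{proof}

\subsection{Functions with measure-valued Laplacian}
Put $\mathcal E(f,\phi)=\int(\langle\nabla f,\nabla\phi\rangle+f\phi)\,d\m$.

\begin{lemma}\label{trunc}
Let $f\in W^{1,2}(X)$ satisfy $|\mathcal E(f,\phi)|\le M\|\phi\|_\infty$ for all $\phi\in W^{1,2}\cap L^\infty$. For every $\lambda>0$ there is a locally Lipschitz $w\in D(\Delta)$ with bounded Laplacian such that
\[
\|w-\Delta w\|_2^2\le\lambda M,\qquad\m(\{f\ne w\})\le M/\lambda .
\]
\end{lemma}

\begin{proof}
Let $T_\epsilon(t)=\max(-1,\min(1,t/\epsilon))$ and $J_\epsilon(t)=\int_0^tT_\epsilon$. The convex coercive functional $\frac12\mathcal E(f-b,f-b)+\lambda\int J_\epsilon(b)\,d\m$ has a minimizer $b_\epsilon\in W^{1,2}(X)$. The function $w_\epsilon=f-b_\epsilon$ satisfies
\[
w_\epsilon-\Delta w_\epsilon=\lambda T_\epsilon(b_\epsilon).
\]
Test this with $T_\delta(b_\epsilon)$. Since $\mathcal E(b_\epsilon,T_\delta(b_\epsilon))\ge0$, we get $\lambda\int T_\epsilon(b_\epsilon)T_\delta(b_\epsilon)\,d\m\le M$. Letting $\delta\to0$ gives $\lambda\|T_\epsilon(b_\epsilon)\|_1\le M$.

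Thus $|w_\epsilon-\Delta w_\epsilon|\le\lambda$ and $\|w_\epsilon-\Delta w_\epsilon\|_2^2\le\lambda M$. Along a sequence $\epsilon\to0$, the $w_\epsilon$ converge weakly in $D(\Delta)$ and, by local compactness, a.e.\ to a function $w$ with the same two bounds. By the maximum principle $|w|\le\lambda$, so $\Delta w$ is bounded and (P5) applies. Finally $|T_\epsilon(b_\epsilon)|\to1$ a.e.\ on $\{f\ne w\}$, and Fatou's lemma gives the measure estimate.
\end{proof}

\begin{lemma}\label{repl}
Let $h\in\mathcal M(U)$ and $B_{2r}(x)\subset U$. There is a harmonic function $h^*$ on $B_r(x)$ with
\[
[h-h^*]_{x,r}\le Cr^2\,\frac{|\Delta h|(B_r(x))}{\m(B_r(x))}.
\]
\end{lemma}

\begin{proof}
Take $h^*$ harmonic with $h-h^*\in W^{1,2}_0(B_r(x))$, and $\phi\in W^{1,2}_0(B_r(x))$ with $-\Delta\phi=\operatorname{sign}(h-h^*)$. Then
\[
\int_{B_r(x)}|h-h^*|\,d\m=\int\langle\nabla h,\nabla\phi\rangle\,d\m\le\|\phi\|_\infty|\Delta h|(B_r(x)),
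\]
and $\|\phi\|_\infty\le Cr^2$ by (P5).
\end{proof}

\begin{proposition}\label{alex}
Let $f\in\mathcal M(U)$. For a.e.\ $x\in A\cap U$ there is an affine function $P_x$ with $[f-P_x(u)]_{x,r}=O(r^2)$. Moreover, Theorem \ref{main} (3) holds.
\end{proposition}

\begin{proof}
After multiplying by a cutoff function, we may assume that $f\in\mathcal M(X)$ has compact support, so that Lemma \ref{trunc} applies. Since $\lambda$ is arbitrary, it suffices to find $P_x$ for a.e.\ $x\in A$ with $f(x)=w(x)$.

First consider $b=f-w\in\mathcal M(X)$. At a.e.\ such $x$, the set $\{b=0\}$ has density one and $|\Delta b|(B_r(x))\le C\m(B_r(x))$. Let $b^*$ be given by Lemma \ref{repl} on $B_r(x)$. Then by (P5),
\[
[b]_{x,r/2}\le C[b-b^*]_{x,r}+\frac{\m(B_{r/2}(x)\cap\{b\neq0\})}{\m(B_{r/2}(x))}\sup_{B_{r/2}(x)}|b^*|\le Cr^2+o(1)[b]_{x,r}.
\]
Once the factor $o(1)$ is below $1/8$, iteration gives $[b]_{x,r}=O(r^2)$.

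Next consider $w$. The $\nabla u^a$ form a basis a.e.\ on $A$, so $\nabla w=c_a\nabla u^a$ there. Let $x$ be a Lebesgue point of $w$ and of all inner products of $\nabla w,\nabla u^1,\dots,\nabla u^k$, at which $[\,|\Hess w|+|\Hess u|\,]_{x,r}$ stays bounded. Put $h=w-c_a(x)u^a$. Expanding $|\nabla h|^2$ shows that $[\nabla h]_{x,r}\to0$. By (P3) and \eqref{tel} applied to $|\nabla h|$, we have $[\nabla h]_{x,r}=O(r)$. Applying \eqref{tel} to $h$ gives $[h-h(x)]_{x,r}=O(r^2)$. This proves the first assertion.

By Lemma \ref{crit}, $f$ is weakly $C^2$, and at a.e.\ $x$ its second order Taylor polynomial $P$ satisfies $[f-P(u)]_{x,r}=o(r^2)$. With $\chi$ as in (P2),
\[
\int\chi\,d\Delta(f-P(u))=\int(f-P(u))\Delta\chi\,d\m=o(\m(B_r(x))).
\]
By \eqref{chain} and Lebesgue's differentiation theorem, the density of $\Delta f$ at a.e.\ $x$ is therefore $g^{ab}(x)\partial_{ab}P$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{angle}]
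The Laplacian comparison theorem \cite{Gi1} gives $d_p\in\mathcal M(X\setminus\{p\})$, so $d_p$ is weakly $C^2$. By (P4) and polarization, $g^{ab}\in\mathcal M$, so $g^{ab}$ is weakly $C^2$. For a.e.\ $x$ we have $\cos\angle pxq=\langle\nabla d_p,\nabla d_q\rangle=g^{ab}\partial_ad_p\,\partial_bd_q$ \cite{Ho,HM}, which is weakly $C^1$. The last assertion follows from Section 3.1.
\end{proof}

\section{$\RCD$ spaces and Ricci limit spaces}
\subsection{The metric, the measure and the Ricci bound}
As just noted, Proposition \ref{alex} applies to $g^{ab}$. So almost all of $A$ splits into Borel sets $E$ on which $g^{ab}=\tilde g^{ab}(u)$ for a uniformly positive definite $C^2$-matrix $\tilde g^{ab}$ on $\R^k$. By Lemma \ref{crit}, for a.e.\ $x\in E$,
\begin{equation}\label{e}
e(r):=\sum_{a,b}[g^{ab}-\tilde g^{ab}(u)]_{x,r}\quad\text{satisfies}\quad\int_0^{r_1}\frac{e(r)}{r^3}\,dr<\infty,\quad e(r)=o(r^2).
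\end{equation}

\begin{proof}[Proof of Theorem \ref{main} (1)]
It remains to treat $\theta$. Fix a typical $x\in E$ and translate so that $u(x)=0$. By \eqref{blow}, $|u|$ is comparable to $d_x$ on some ball $B_{r_0}(x)$. Put $\nu_x=u_\#(\m|_{B_{r_0}(x)})$ and $Q=(-1,1)^k$. For small $r$, the part of this ball mapped into $rQ$ lies in $B_{Cr}(x)$. So $\nu_x(rQ)\le Cr^k$.

Let $G^{ab}$ be the first order Taylor polynomial of $\tilde g^{ab}$ at $0$, and $G_{ab}$ the inverse matrix. For $\phi\in C_c^\infty(rQ)$, harmonicity of $u^b$ gives $\int_{B_{r_0}(x)}g^{ab}\partial_a\phi(u)\,d\m=0$. By \eqref{e},
\[
\Big|\int G^{ab}\partial_a\phi\,d\nu_x\Big|\le Cr^{k+2}\|\nabla\phi\|_\infty .
\]
Let $\ell$ be the linear function with $\partial_c\ell=(G^{ab}\partial_aG_{bc})(0)$. Given $\Phi\in C_c^\infty(rQ,\R^k)$, take $\phi_b=e^{-\ell}G_{bc}\Phi^c$. Then
\[
G^{ab}\partial_a\phi_b=e^{-\ell}\big(\operatorname{div}\Phi+(G^{ab}\partial_aG_{bc}-\partial_c\ell)\Phi^c\big).
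\]
The coefficient of $\Phi^c$ is $O(r)$ and $\|\Phi\|_\infty\le Cr\|\nabla\Phi\|_\infty$. Hence
\[
\Big|\int e^{-\ell}\operatorname{div}\Phi\,d\nu_x\Big|\le Cr^{k+2}\|\nabla\Phi\|_\infty .
\]

Integrating in one variable at a time, every $\psi\in C_c^\infty(Q)$ of mean zero is the divergence of a field in $C_c^\infty(Q,\R^k)$ with $C^1$-norm at most $C\|\psi\|_{C^1}$. Thus
\begin{equation}\label{mz}
\Big|\int\psi(z/r)e^{-\ell}d\nu_x\Big|\le Cr^{k+2}\|\psi\|_{C^1}\qquad\text{if }\int\psi\,dz=0.
\end{equation}
Fix $\eta\in C^\infty_c(Q)$ with integral one and put $a(r)=r^{-k}\int\eta(z/r)e^{-\ell}d\nu_x$. By \eqref{mz}, $|a(r)-a(r/2)|\le Cr^2$. Since $x$ is a density point of $A$ and $0$ is a Lebesgue point of $\theta1_{u(A)}$, we have $a(r)\to\theta(x)$. So $|a(r)-\theta(x)|\le Cr^2$.

Now apply \eqref{mz} to $\psi-\eta\int\psi$ for an arbitrary $\psi\in C_c^\infty(Q)$, and then replace $\psi$ by $\psi e^{\ell(r\,\cdot)}$. With $P_x=\theta(x)(1+\ell)$ we obtain
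\begin{equation}\label{dens}
\Big|\int\psi(z/r)\,(d\nu_x-P_x\,dz)\Big|\le Cr^{k+2}\|\psi\|_{C^1}.
\end{equation}

Undo the translation, and split almost all of $E$ into sets of small diameter on which $r_0$ and all constants are uniform. Let $x,y$ lie in one such set and $r=|u(x)-u(y)|$. The measures $\nu_x$ and $\nu_y$ agree on $u(x)+rQ\subset u(y)+2rQ$. Subtracting \eqref{dens} at $y$ from \eqref{dens} at $x$ gives
\[
\Big|\int\psi(z)\,(P_x-P_y)(u(x)+rz)\,dz\Big|\le Cr^2\|\psi\|_{C^1}.
\]
This implies \eqref{wh} with $j=2$. So $\theta$ is weakly $C^2$, and a.e.\ $\partial_c\theta=\theta g^{ab}\partial_ag_{bc}=-\theta g_{bc}\partial_ag^{ab}$. This is the identity $\partial_a(\theta g^{ab})=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curv} (1)]
Let $L=\theta^{-1}\partial_a(\theta g^{ab}\partial_b)$ be the weighted Laplacian of $(g,V)$. Its first order coefficients are weakly $C^1$ and vanish a.e., so their derivatives also vanish a.e.

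For a quadratic polynomial $P$, the function $f=P(u)$ satisfies the assumptions of (P4). Take absolutely continuous parts in \eqref{boch}, using Theorem \ref{main} (3) for $|\nabla f|^2$ and \eqref{chain} for $\Delta f$. We get, a.e.\ on $A$,
\[
\tfrac12L|\nabla P|^2-\langle\nabla P,\nabla LP\rangle\ge K|\nabla P|^2+\tfrac1N(LP)^2 .
\]
The classical Bochner formula involves only the $2$-jets of $g$ and $V$. It turns this inequality into
\[
|\Hess P|^2+(\Ric+\Hess V)(\nabla P,\nabla P)\ge K|\nabla P|^2+\tfrac1N\big(\operatorname{tr}\Hess P-dV(\nabla P)\big)^2 .
\]
At a.e.\ point this holds for all $P$ with rational coefficients, hence for all $P$. Choosing $\nabla P=\xi$ and $\Hess P=tg$ at that point gives
\[
(\Ric+\Hess V)(\xi,\xi)\ge K|\xi|^2+\tfrac1N(kt-dV(\xi))^2-kt^2\qquad(t\in\R).
\]
If $N>k$, take $t=-dV(\xi)/(N-k)$. If $N=k$, the right side is affine in $t$, which forces $dV=0$ a.e. Then $\Hess V=0$ a.e.\ as well.
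\end{proof}

\subsection{Weak $C^4$-regularity of harmonic functions}
Put $\mathcal L=\tilde g^{ab}\partial_{ab}$. Let $\mathcal P$ be the space of Euclidean harmonic polynomials of degree at most $4$. If $H\in\mathcal P$ has homogeneous parts $H_i$, put $\|H\|_r=\sum r^i|H_i|$ and $|H|=\|H\|_1$, for fixed norms $|H_i|$.

\begin{lemma}\label{FH}
For a.e.\ $x\in E$, after normalizing at $x$, there is a linear map $H\mapsto F_H$ from $\mathcal P$ to $C^2$-functions near $0$ with the following properties:
\begin{enumerate}
\item $F_H=H+O(|z|^{i+1})$ if $H$ is homogeneous of degree $i$;
\item $\mathcal LF_H=O(|z|^3)$;
\item $F_H$ differs from a polynomial of degree at most $3$ by $O(|z|^4)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $H$ homogeneous of degree $0$, $1$ or $4$, take $F_H=H$. For degree $3$, add to $H$ a homogeneous quartic whose Euclidean Laplacian is $-z^c\partial_c\tilde g^{ab}(0)\partial_{ab}H$.

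For degree $2$, consider any point $z_1$ and a small ball around it. Solve $\mathcal LF=0$ on this ball, with boundary values running through a basis of the quadratic forms in $z-z_1$ annihilated by $\tilde g^{ab}(z_1)\partial_{ab}$. Rescaled to the unit ball, the coefficients are $C^1$-close to constants. By the Schauder estimates \cite[Chapter 6]{GT}, the Hessians of the solutions are uniformly close to those of the quadratic forms, and so are linearly independent at every point $z$ of the ball. By counting dimensions, they span the symmetric matrices $S$ with $\tilde g^{ab}(z)S_{ab}=0$.

Since $\tilde g\in C^2$, the solutions lie in $W^{4,q}_{\loc}$ for all $q<\infty$ \cite[Theorem 9.19]{GT}. So they are $C^3$, and their third derivatives are differentiable a.e. At a point of differentiability, a linear combination of them minus its affine part serves as $F_H$. Countably many such balls cover $\R^k$.
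\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
Let $f$ be harmonic near a point $x$ at which \eqref{blow}, \eqref{e} and Lemma \ref{FH} hold, and normalize at $x$.

\begin{claim}\label{decay}
There are $\tau\in(0,1/4)$ and $C_0$ such that, for all small $r$ and every harmonic $h$ on $B_r(x)$, some $H\in\mathcal P$ satisfies
\[
\|H\|_r\le C_0[h]_{x,r},\qquad[h-F_H(u)]_{x,\tau r}\le\tfrac12\tau^4[h]_{x,r}.
\]
\end{claim}

To see this, consider any $r_i\to0$ and harmonic $h_i$ with $[h_i]_{x,r_i}=1$. By (P5), a subsequence converges, after rescaling, to a harmonic function $h_\infty$ on the Euclidean ball of radius $1/2$, bounded by a fixed constant. Use the limit of $u/r_i$ as coordinates. The Taylor polynomial $T\in\mathcal P$ of $h_\infty$ satisfies $|T|\le C_0$ and $|h_\infty-T|\le C_0|z|^5$ for $|z|\le1/4$, with $C_0$ independent of the sequence. For $H=T(\cdot/r_i)$, Lemma \ref{FH} (1) shows that the rescalings of $F_H(u)$ converge uniformly to $T$. So if $C_0\tau<1/4$, the claim holds for large $i$ along the subsequence. This proves the claim by contradiction.

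Fix a small $r_0$ and put $r_j=\tau^jr_0$ and $\epsilon_j=r_j^{-2}e(r_j)+r_j$. By \eqref{e} and doubling, $\sum\epsilon_j<\infty$. We construct $H^j\in\mathcal P$, starting from $H^0=0$. Put
\[
h_j=f-F_{H^j}(u),\qquad a_j=r_j^{-4}[h_j]_{x,r_j}.
\]
By \eqref{chain} and Lemma \ref{FH} (2), $[\Delta h_j]_{x,r_j}\le C|H^j|\epsilon_jr_j^2$. Lemma \ref{repl} gives a harmonic $h_j^*$ with $[h_j-h_j^*]_{x,r_j}\le C|H^j|\epsilon_jr_j^4$. Apply Claim \ref{decay} to $h_j^*$, and let $H^{j+1}=H^j+H$. Then, for a constant $C_1$,
\begin{equation}\label{iter}
a_{j+1}\le\tfrac12a_j+C_1\epsilon_j|H^j|,\qquad r_j^{-4}\|H^{j+1}-H^j\|_{r_j}\le C_1\big(a_j+\epsilon_j|H^j|\big).
\end{equation}
Since $|H|\le r^{-4}\|H\|_r$ for $r\le1$, the numbers $S_j=|H^j|+2C_1a_j$ satisfy $S_{j+1}\le(1+C\epsilon_j)S_j$. So they are bounded, and \eqref{iter} gives $\sum a_j<\infty$. Consequently $H^j$ converges to some $H^\infty$, and
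\[
r_j^{-4}\|H^\infty-H^j\|_{r_j}\le\sum_{l\ge j}r_l^{-4}\|H^{l+1}-H^l\|_{r_l}\le C .
\]
As $|F_H(u)|\le C\|H\|_r$ on $B_r(x)$, we conclude that $[f-F_{H^\infty}(u)]_{x,r}=O(r^4)$. By Lemma \ref{FH} (3), Lemma \ref{crit} applies with $j=4$.
\end{proof}

\subsection{Expansion of the distance}
Let $d_{\tilde g}$ be the distance on $\R^k$ of the Riemannian metric with inverse matrix $\tilde g^{ab}$.

\begin{proposition}\label{dist}
For a.e.\ $x\in E$ we have $[\,d_x-d_{\tilde g}(u(x),u(\cdot))\,]_{x,r}=o(r^3)$.
\end{proposition}

\begin{proof}
Normalize at $x$. Let $G$ be the smooth metric near $0$ whose inverse matrix $G^{ab}$ is the second order Taylor polynomial of $\tilde g^{ab}$. Then
\begin{equation}\label{osc}
d_{\tilde g}=d_G+o(r^3)\quad\text{on the Euclidean ball of radius }r.
\end{equation}
Put $\rho=d_G(0,u(\cdot))$ and $\omega=\sum|g^{ab}-G^{ab}(u)|$. Then $[\omega]_{x,r}=o(r^2)$, and $\rho/d_x\to1$ at $x$. It suffices to prove $[d_x-\rho]_{x,r}=o(r^3)$.

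For a unit vector $\xi\in\R^k$, put $h_\xi=(g^{ab}-G^{ab}(u))\xi_a\xi_b$. By \eqref{boch} and \eqref{chain}, $\Delta h_\xi\ge-C$ near $x$. Applying (P5) on balls of radius $\epsilon r$ gives
\[
h_\xi\le C(\epsilon)[\omega]_{x,2r}+C\epsilon^2r^2\quad\text{a.e.\ on }B_r(x).
\]
Since $\epsilon$ is arbitrary, $(g^{ab})\le(1+o(r^2))(G^{ab}(u))$ a.e.\ on $B_r(x)$. Hence $|\nabla\rho|\le1+o(r^2)$ there. The Sobolev-to-Lipschitz property of $\RCD$ spaces now gives $\rho\le d_x+o(r^3)$ on $B_{r/3}(x)$.

It remains to estimate $\psi=(d_x-\rho)^+$. We work in a small fixed ball around $x$, where $\psi\le\rho$. By \eqref{chain},
\[
|\nabla\rho|^2=1+O(\omega),\qquad\Delta(\rho^2/2)=k+O(\rho+\omega).
\]
Since $|\nabla d_x|\le1$, also $\langle\nabla\rho,\nabla\psi\rangle\le(|\nabla\rho|-|\nabla\rho|^2)^+\le C\omega$. The vector field
\[
W=(\rho^{-k-1/2}-r^{-k-1/2})^+\,\nabla(\rho^2/2)
\]
satisfies $-\operatorname{div}W\ge\rho^{-k-1/2}(\frac12-C\rho-C\omega)$ on $\{0<\rho<r\}$. We integrate $\langle W,\nabla\psi\rangle$ by parts. The singularity at $x$ is harmless: cutting it off at scale $s$ costs $O(s^{1/2})$, because $\psi\le\rho$ and $\m(B_s(x))\le Cs^k$. For small $r$ we obtain
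\[
\frac14\int_{\{\rho<r\}}\psi\rho^{-k-1/2}d\m\le C\int_{\{\rho<r\}}\omega\rho^{1/2-k}d\m=o(r^{5/2}),
\]
where the last step is a sum over dyadic annuli. Hence $\int_{\{\rho<r\}}\psi\,d\m=o(r^{k+3})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curv} (2)]
By Egorov's theorem, almost all of $E$ is covered by sets $E'$ on which Proposition \ref{dist} holds uniformly. Let $x$ be a density point of $E'$. For $y\in E'\cap B_r(x)$ we have $B_r(x)\subset B_{2r}(y)$. So the mean over $z\in B_r(x)$ of $|d(y,z)-d_{\tilde g}(u(y),u(z))|$ is $o(r^3)$, uniformly in $y$. By Chebyshev's inequality and \eqref{osc},
\[
|d(y,z)^2-d_G(u(y),u(z))^2|\le\epsilon r^4/2
\]
for a proportion of pairs tending to $1$. The curvature tensor of $G$ at $0$ is $\Rm_x$. Put $v=\exp_0^{-1}\circ u$, where $\exp_0$ is the exponential map of $G$. The assertion follows from the classical expansion
\[
d_G(\exp_0v,\exp_0w)^2=|v-w|^2-\tfrac13\Rm(v,w,w,v)+O((|v|+|w|)^5).\qedhere
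\]
\end{proof}

\subsection{Integral bounds for the curvature tensor}
Let $X$ be as in Theorem \ref{Lp}, so that $k=n$ and $\m=\mathcal H^n$. Let $v_{-1}(R)$ be the volume of a hyperbolic $R$-ball, and put
\[
Y_R=\{x\in B_1(x_0):\m(B_R(x))\ge(1-\delta)v_{-1}(R)\}.
\]
These sets increase as $R$ decreases, and cover almost all of $B_1(x_0)$. Given $\epsilon>0$, there is $\delta=\delta(n,\epsilon)>0$ such that the following hold for $R\le\delta$.

(S1) If $x\in Y_R$ and $r\le\delta R$, then $\m(B_r(x))$ is comparable to $r^n$, and there is a harmonic map $u:B_{5r}(x)\to\R^n$ with
\[
|\nabla u|\le C(n),\qquad[g^{ab}-\delta^{ab}]_{x,5r}+r^2\big[|\Hess u|^2\big]_{x,5r}\le\epsilon .
\]
This is volume rigidity together with the existence of splitting maps \cite{CC,CC1,BPS}.

(S2) $B_1(x_0)\setminus Y_R$ is covered by $C(n,v_0,\delta)R^{2-n}$ balls of radius $R$. Indeed, a ball sufficiently close to a cone splitting off $\R^{n-1}$ is almost Euclidean \cite{CC1}. By volume convergence, $B_1(x_0)\setminus Y_R$ therefore lies in a quantitative stratum $S^{n-2}_{\epsilon',CR}$. The $r$-neighborhood of $S^{n-2}_{\epsilon',r}$ has volume at most $Cr^2$ in $B_1(x_0)$ by \cite[Theorem 1.7]{CJN}.

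\begin{lemma}\label{weak}
In the situation of \textup{(S1)}, rescale so that $r=1$. Let $Z$ be the set of points in $B_1(x)$ at which $\frac12I\le(g^{ab})\le2I$. Then
\[
\m(Z\cap\{|\Rm|>\lambda\})\le C(n)/\lambda\qquad(\lambda>0).
\]
\end{lemma}

\begin{proof}
Here all constants depend only on $n$. For $h=u^a$ and $h=u^a+u^b$, the measure $\Delta|\nabla h|^2+C\m$ is nonnegative by \eqref{boch}. Testing it with a cutoff function and polarizing gives $|\Delta g^{ab}|(B_2(x))\le C$. Also $|\nabla g^{ab}|\le C|\Hess u|$. So Lemma \ref{trunc} applies with $M\le C$ to $\chi g^{ab}$, where $\chi$ is the cutoff in (P2). Using (P3), we get functions $w^{ab}$ with
\[
\m(B_1(x)\cap\{w^{ab}\ne g^{ab}\})\le C/\lambda,\qquad\int|\Hess w^{ab}|^2d\m\le C\lambda .
\]
Almost all of $Z$ is covered by charts with coordinate map $u$. In them $\partial_cw^{ab}=g_{cd}\langle\nabla w^{ab},\nabla u^d\rangle$. Differentiate this using (P3) and locality. At a.e.\ point of $Z$ where $w^{ab}=g^{ab}$ for all $a,b$, we find
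\[
|\Rm|\le C\big(|\partial^2g|+|\partial g|^2\big)\le C\Big(\sum_{a,b}|\Hess w^{ab}|+|\Hess u|^2\Big).
\]
By Chebyshev's inequality, the right side exceeds $\lambda$ on a set of measure at most $C/\lambda$.
\end{proof}

\begin{proof}[Proof of the estimate in Theorem \ref{Lp}]
Fix $p<1$. We first show that, if $\epsilon=\epsilon(n,p)$ is small, then
\begin{equation}\label{local}
\int_{B_r(x)\cap Y_R}|\Rm|^pd\m\le C(n,p)r^{n-2p}\qquad(x\in Y_R,\ r\le\delta R).
\end{equation}
Rescale so that $r=1$ and take $u$ from (S1). For $\eta>0$, call $y\in B_1(x)\cap Y_R$ \textit{bad} if $s^{2p}[|\Hess u|^2]_{y,s}>\eta$ for some $s\le1/5$. If $y$ is a Lebesgue point of $g^{ab}$ which is not bad, then \eqref{tel} gives
\[
|g^{ab}(y)-\delta^{ab}|\le C\epsilon+C\sqrt\eta\sum_{i\ge0}2^{-i(1-p)}.
\]
Fix $\eta=\eta(n,p)$ so small that this implies $y\in Z$ for small $\epsilon$. By Lemma \ref{weak}, $\int_Z|\Rm|^pd\m\le C(n,p)$. By Vitali's lemma, the bad points are covered by balls $B_{r_i}(y_i)$ with $y_i\in Y_R$, $r_i\le1$ and
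\[
\sum_ir_i^{n-2p}\le\frac C\eta\int_{B_2(x)}|\Hess u|^2d\m\le\frac{C\epsilon}\eta\le\frac12,
\]
provided $\epsilon$ is small. Repeat the argument in each of these balls. The $j$-th generation contributes at most $C2^{-j}$ to the integral, and the set left over after it has measure at most $C2^{-j}$. This proves \eqref{local}.

Now let $R_j=2^{-j}\delta$. By (S2) and doubling, $Y_{R_j}\setminus Y_{R_{j-1}}$ is covered by $CR_j^{2-n}$ balls of radius $\delta R_j$ centered in it, and $Y_{R_0}$ is covered by $C$ such balls. So \eqref{local} gives $\int_{B_1(x_0)}|\Rm|^pd\m\le C\sum_jR_j^{2-2p}<\infty$.
\end{proof}

\subsection{Examples}
We finish by proving the two optimality statements.

\begin{proof}[Optimality in Theorem \ref{main}]
Put $n_j=2^{j^2}$ and define a positive $C^2$-function on $\R/\mathbf Z$ by
\[
\beta(s)=1-\sum_{j\ge1}4^{-j}(2\pi n_j)^{-2}\cos2\pi n_js,\qquad\text{so that}\quad\beta''=\sum_{j\ge1}4^{-j}\cos2\pi n_js .
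\]
Then $\beta''$ is not H\"older continuous on any set of positive measure. Indeed, near a density point and for large $j$, such a set contains $s,s'$ with $|s-s'|\le1/n_j$ and $\cos2\pi n_js-\cos2\pi n_js'\ge1$. In $\beta''(s)-\beta''(s')$, the later terms contribute at most $\frac23 4^{-j}$ and the earlier ones $o(4^{-j})$. So the difference is at least $4^{-j-1}$, whereas $n_j^{-\alpha}=o(4^{-j})$ for every $\alpha>0$.

On the $3$-torus take $g=\beta^2ds^2+\beta(dy^2+dz^2)$. Mollifying $\beta$ exhibits $g$ as a noncollapsed limit of smooth metrics with uniformly bounded curvature. We have
\[
\Delta=\beta^{-2}\partial_s^2+\beta^{-1}(\partial_y^2+\partial_z^2),
\]
so $(s,y,z)$ are local harmonic coordinates. In them $g_{yy}=\beta$ and $\theta=\beta^2$ are not weakly $C^{2,\alpha}$. Since $\Delta\beta$ is bounded, (3) cannot be improved either. If $B''=\beta$, then $f=y^2-2B(s)$ is harmonic and $\partial_s^4f=-2\beta''$. So neither $f$ nor the transition map to the harmonic chart $(s,y,z+f)$ is weakly $C^{4,\alpha}$.

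Finally, the scalar curvature equals $-2\beta^{-3}\beta''$ plus a $C^1$-function. Hence $g$ is not weakly $C^{2,\alpha}$ in any chart of positive measure that is weakly $C^3$-compatible with the harmonic ones. Products with flat tori give examples in all dimensions $n\ge3$.
\end{proof}

\begin{proof}[Failure of Theorem \ref{Lp} for $p\ge1$ and $n\ge4$]
By H\"older's inequality and by taking products with circles, it suffices to treat $p=1$ and $n=4$. On $(\R/2\pi\mathbf Z)^4$ consider
\[
g=dx^2+dy^2+e^{2a}dz_1^2+e^{2b}dz_2^2,\qquad a=a(x,y),\quad b=b(x,y).
\]
Let $D^2$ and $\Delta_0$ be the flat Hessian and Laplacian in $(x,y)$, and let $e_1,e_2$ be the unit vectors along $z_1,z_2$. The Ricci tensor is block diagonal. Up to terms quadratic in $da$ and $db$,
\[
\Ric|_{(x,y)}=-D^2(a+b),\quad\Ric(e_1,e_1)=-\Delta_0a,\quad\Ric(e_2,e_2)=-\Delta_0b,
\]
and the sectional curvature of the plane spanned by $\partial_y$ and $e_1$ is $-a_{yy}$.

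Fix $J\in\mathbf N$ and take the imaginary part of a Riesz product,
\[
f(y)=\frac12\operatorname{Im}\prod_{j=1}^J\big(1+iJ^{-1/2}\cos4^jy\big).
\]
Then $|f|\le\frac12e^{1/2}<1$, and the Fourier coefficients satisfy $\hat f(0)=0$ and $\hat f(4^j)=1/(4\sqrt J)$ for $1\le j\le J$. Let $\zeta(x)$ be a smooth probability density on the circle, supported in $|x|\le4^{-J}$. Choose smooth periodic functions $h(x)$ and $w(x,y)$ with
\[
-h''=\zeta-\frac1{2\pi},\qquad-\Delta_0w=\zeta(x)f(y),
\]
and put $a=h+w$, $b=h-w$. Since $\zeta\ge0$ and $1\pm f\ge0$, the three expressions for $\Ric$ above are all at least $-1/\pi$.

The Green function of $-\partial_x^2+q^2$ on the circle is at least $e^{-q|x|}/(2q)$. So for $q=4^j$ and $|x|\le4^{-j}$, the $q$-th Fourier coefficient of $w(x,\cdot)$ is at least $c/(q\sqrt J)$. Hence $\int|w_{yy}(x,y)|\,dy\ge c4^j/\sqrt J$ for these $x$. Integrating over $4^{-j-1}<x<4^{-j}$ and summing over $1\le j\le J$ gives
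\[
\iint|a_{yy}|\,dx\,dy\ge c\sqrt J ,
\]
with $c>0$ an absolute constant.

Now replace $a$ and $b$ by $l^{-2}a(lx,ly)$ and $l^{-2}b(lx,ly)$, for a large integer $l$. The second derivatives keep their distribution, while the functions and their first derivatives tend to zero uniformly as $l\to\infty$. So for large $l$ the metric is as $C^1$-close to the flat one as we wish, $\Ric\ge-1$, and $\int|\Rm|\ge c\sqrt J$. Its unit balls have volume bounded below, and a bounded number of them cover the torus. Since $J$ is arbitrary, no uniform $L^1$-bound holds.
\end{proof}

\end{document}
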